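\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\fin}{\hfill\rule{2.5mm}{2.5mm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theor}{Theorem}
\newtheorem{coro}[theor]{Corollary}

\title{\bf Blow-up behavior outside a set of codimension two for a semilinear wave equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\bf Abstract}: Let $u$ be any blow-up solution of the focusing wave equation in $\R^N$, with a subconformal or conformal power. We prove that at every blow-up point outside a set of Hausdorff dimension at most $N-2$, the solution and its blow-up graph agree, up to a power error, with those of an exact one-dimensional solution in a suitable Lorentz frame. At all these points, we obtain the resolution into explicit solitons, their signs and their motion, and the corner shape of the graph in the characteristic case. The cubic equation in $\R^3$ is included, thanks to a rigidity theorem for solutions which do not radiate.}

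\medskip

{\bf MSC 2020 Classification}: 35L05, 35L71, 35L67, 35B44, 35B40

\medskip

{\bf Keywords}: Wave equation, soliton resolution, characteristic point, conformal exponent.

\section{Introduction}
This paper deals with real-valued solutions of
\begin{equation}\label{equ}
\Box u\equiv\partial_t^2u-\Delta u=f(u)\equiv|u|^{p-1}u,\qquad (u,\partial_tu)(0)\in H^1_{\rm loc,u}\times L^2_{\rm loc,u}(\R^N),
\end{equation}
where the subscript means that the norms on unit balls are uniformly bounded. We assume that
\begin{equation}\label{condp}
N\ge2,\qquad 1<p\le 1+\frac4{N-1},
\end{equation}
and we set $q=p+1$, $\beta=\frac2{p-1}$ and $\alpha=\beta-\frac{N-1}2\ge0$. The case $\alpha=0$ is the conformal case.

A solution which is not global has a maximal influence domain $D=\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz (see Alinhac \cite{Al}). We write $\Gamma=\{(T(x),x)\}$ for the blow-up graph. A point $x_0$ is non-characteristic if $T(x)\ge T(x_0)-\delta_0|x-x_0|$ near $x_0$ for some $\delta_0<1$. Such points form the set $\RR$. The other points are characteristic and form the set $\CS$.

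\bigskip

In one space dimension, the behavior at every point of $\Gamma$ was determined by Merle and Zaag \cite{MZ07,MZ08,MZ12a,MZ12b} and C\^ote and Zaag \cite{CZ}. In \cite{MZ11}, Merle and Zaag carried their description over to radial solutions away from the origin, in the range \eqref{condp}. Without symmetry, the literature provides the blow-up rate \cite{AM,MZ03,MZ05}, the regularity of $\Gamma$ under positivity conditions (Caffarelli and Friedman \cite{CF}), stability results near ODE-type solutions (\cite{MZ15,MZ16}, Kadar and Li \cite{KL}), and particular constructions \cite{MZ18}. We refer to Zaag \cite{Z} for a recent survey.

Two obstacles stand in the way of a general description. First, the self-similar solutions are not classified when $N\ge2$, and there are infinitely many of them (see \cite{BBMW}). Second, in the conformal case, the dissipation of the Lyapunov functional is carried by the boundary of the light cone, which is where the solitons concentrate at a characteristic point.

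\bigskip

Our aim is to show that the one-dimensional description holds nevertheless for {\it every} solution. The role of the origin in \cite{MZ11} is played by a set of dimension at most $N-2$. The paper is divided as follows:\\
- Section \ref{secres} contains the results.\\
- In Section \ref{secbound}, we rewrite \eqref{equ} on hyperbolic space and bound the solution.\\
- In Section \ref{secrig}, we show that all limits are self-similar.\\
- In Section \ref{seccomp}, we compare the behaviors at two nearby points.\\
- In Section \ref{secdim}, we estimate the exceptional set.\\
- In Section \ref{sec1d}, we construct the one-dimensional solution.

\section{Blow-up results outside a set of codimension two}\label{secres}
Given $z=(T(x_0),x_0)$ and a Lorentz transformation $\Lambda$ preserving the time orientation, the function $\tilde u(X)=u(z+\Lambda X)$ solves \eqref{equ} near the origin, below a $1$-Lipschitz graph $\tilde T$ with $\tilde T(0)=0$. Its similarity variables are
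\[
\tilde w(Y,s)=e^{-\beta s}\tilde u(-e^{-s},e^{-s}Y),\qquad |Y|<1,
\]
with the weight $\rho(Y)=(1-|Y|^2)^\alpha$. The one-dimensional solitons are
\[
\kappa(d,Y_1)=\kappa_0\frac{(1-d^2)^{\beta/2}}{(1+dY_1)^\beta},\qquad |d|<1,\qquad \kappa_0^{p-1}=\beta(\beta+1).
\]
They all have the same norm in $L^{p+1}(\rho\,dY)$.

\begin{theor}[Blow-up is one-dimensional outside a set of codimension two]\label{thmain}
Assume \eqref{condp} and let $u$ be a blow-up solution of \eqref{equ}. There is a set $\Sigma\subset\R^N$ of Hausdorff dimension at most $N-2$ with the following property. For every $x_0\notin\Sigma$, there exist $\Lambda$, $\mu>0$, $C>0$ and a solution $U(t,x_1)$ of the one-dimensional equation, with $H^1\times L^2$ data at some negative time and blow-up curve $T_U$, such that $T_U(0)=0$ and:\\
(i) {\bf (The solution)} If $W$ denotes $U$ in similarity variables at the origin, then for $s$ large,
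\[
\int_s^\infty\!\int_{|Y|<1}|\tilde w(Y,s')-W(Y_1,s')|^{p+1}\rho\,dY\,ds'\le Ce^{-\mu s}.
\]
(ii) {\bf (The graph)} For $|x|$ small, $|\tilde T(x)-T_U(x_1)|\le C|x|^{1+\mu}$.
\end{theor}

\begin{coro}[Soliton resolution and shape of the blow-up graph]\label{corsol}
For every $x_0\notin\Sigma$, there are an integer $k\ge1$, a sign $e^*=\pm1$ and constants $c_i$ such that
\[
\int_s^{s+1}\!\int_{|Y|<1}\Big|\tilde w(Y,s')-e^*\sum_{i=1}^k(-1)^i\kappa(-\tanh\zeta_i(s'),Y_1)\Big|^{p+1}\rho\,dY\,ds'\to0
\]
as $s\to\infty$, where $\zeta_i(s)=\big(i-\frac{k+1}2\big)\frac{p-1}2\log s+c_i$. Moreover:\\
(i) If $k=1$, then $x_0\in\RR$, $T$ is differentiable at $x_0$ and $|\nabla T(x_0)|<1$.\\
(ii) If $k\ge2$, then $x_0\in\CS$ and, for $|x|$ small,
\[
\tilde T(x)=-|x_1|+\frac{\gamma(x_1)\,|x_1|}{|\log|x_1||^{\frac{(k-1)(p-1)}2}}+O(|x|^{1+\mu}),\qquad \frac1C\le\gamma\le C.
\]
In particular, $\CS\setminus\Sigma$ is covered by countably many Lipschitz hypersurfaces.
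\end{coro}
{\bf Remark}: By (ii), $\Gamma$ is tangent to the backward light cone along two generators at each point of $\CS\setminus\Sigma$. Whether this tangency persists in higher dimensions was asked in \cite{MZ15}. We do not estimate here the total measure of $\CS$, which is the object of a conjecture in \cite{MZ12b,MZ11}.\\
{\bf Remark}: The dimension $N-2$ is optimal. When $p<5$, the stationary version of \eqref{eqv} on the hyperbolic plane has radial sign-changing solutions in $H^1$ (see Bhakta and Sandeep \cite{BS}). They give self-similar solutions which are $C^1$ up to the light cone. After adding $N-2$ dummy variables, $\Sigma$ contains an $(N-2)$-plane.\\
{\bf Remark}: Corollary \ref{corsol} contradicts one assertion of \cite{MZ18}, namely that the points on the edges of the pyramid built there are non-characteristic, with a truly two-dimensional stationary profile. There is an independent obstruction to that assertion. The solution of \cite{MZ18} is odd across the edges. Let $\alpha>0$ and let $w\in H^1(|Y|<1)$ be stationary and odd in $Y_1$. Multiply its equation by $\rho\,(\partial_1w-Y_1(Y\cdot\nabla w+\beta w))$ and integrate on $\{Y_1>0\}$, in the manner of Esteban and Lions \cite{EL}. This gives $\int_{Y_1=0}(\partial_1w)^2\rho=0$, hence $w=0$ by unique continuation. We make no use of \cite{MZ18}.

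\bigskip

{\it Proof of Corollary \ref{corsol} assuming Theorem \ref{thmain}}: We use the following one-dimensional results. If $0$ is non-characteristic for $U$, then $T_U$ is $C^1$ near $0$, $|T_U'(0)|<1$, and $W(s)\to\pm\kappa(T_U'(0))$ in the energy space \cite{MZ07,MZ08}. Otherwise, the difference between $W(s)$ and the above sum tends to zero in the energy space for some $k\ge2$ \cite{MZ12a,CZ}, and $T_U$ has the expansion in (ii) without the last term \cite{MZ12b}. The energy norm controls the norm of $L^{p+1}((1-Y_1^2)^\beta dY_1)$ \cite{MZ07}. Since $\int\rho\,dY_2\cdots dY_N=C(1-Y_1^2)^\beta$, the decomposition, (i) and (ii) follow.

In case (ii), we have in the original frame
\[
T(x_0+x)=T(x_0)+\min(\omega_1\cdot x,\omega_2\cdot x)+o(|x|)
\]
with distinct unit vectors $\omega_1,\omega_2$. Split these points into countably many classes, in each of which the $\omega_i$ vary by at most $\eps$ and the remainder is at most $\eps|x|$ on a fixed ball, with $\eps\ll|\omega_1-\omega_2|$. Adding the expansions at two close points $x_0$ and $x_0+x$ of a class gives $|(\omega_1-\omega_2)\cdot x|\le C\eps|x|$. Thus each class is locally a Lipschitz graph.\fin

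\section{Hyperbolic variables and a uniform bound}\label{secbound}
We use without further comment the Cauchy theory in the energy class, on flat or hyperboloidal slices (see \cite{GSV,LS}). Since $(p-1)\frac{N+1}2\le q$, the Strichartz estimates show that a solution can be continued as long as its space-time $L^q$ norm stays finite.

We first modify $u$ in the past. Take $0<t_0<t_1<\inf T$ with $t_1-t_0$ small, and a smooth $\chi(t)\ge0$ equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_1$. Solve $\Box u_*=\chi^{p-1}f(u_*)$ backwards from the data of $u$ at $t_1$, and replace $u$ by $\chi u_*$ for $t\le t_1$. Then $u=0$ for $t\le t_0$ and $\Box u=f(u)+F$, where $F=2\chi'\partial_tu_*+\chi''u_*\in L^2_{\rm loc}$.

Let $\langle X,X'\rangle=-tt'+x\cdot x'$, and let $\HH=\{y=(y_0,y'):\langle y,y\rangle=-1,\ y_0>0\}$ be hyperbolic space. We write $d$ for its distance, $o=(1,0)$ and $d(y)=d(y,o)$. The Euclidean norm in the rest frame of $y$ is given by
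\[
|\xi|_y^2=\langle\xi,\xi\rangle+2\langle\xi,y\rangle^2,\qquad\mbox{and}\qquad |\xi|_y\le e^{d(y,\bar y)}|\xi|_{\bar y}.
\]
For a vertex $z\in\R^{1+N}$, set
\[
v_z(\tau,y)=e^{-\beta\tau}u(z-e^{-\tau}y).
\]
We say that $v_z$ is defined up to time $s$ if all these points lie below $\Gamma$ for $\tau\le s$. If $z\in\Gamma$, this holds for all $s$. With $A=-\Delta_\HH-\frac{(N-1)^2}4\ge0$, we have
\begin{equation}\label{eqv}
(\partial_\tau+\alpha)^2v_z+Av_z=f(v_z)+g_z,\qquad g_z=e^{-(\beta+2)\tau}F(z-e^{-\tau}y).
\end{equation}
The solitons become $Q_b(y)=\kappa_0(\cosh d(y,b))^{-\beta}$, $b\in\HH$.

Fix a compact part $\Gamma_0$ of $\Gamma$. All vertices will lie near $\Gamma_0$, and constants may depend on $u$ and $\Gamma_0$. After a dilation, $v_z$ is supported in $\{\tau\ge0,\ d(y)\le\tau+C\}$. We introduce the slabs $S_j=[j-1,j]\times\HH$, the cells $K(j,y)=[j-1,j]\times B(y,1)$, and the norms
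\[
\|v\|_j=\|v\|_{L^q(S_j)},\qquad \|g\|'_j=\|g\|_{L^{q'}(S_j)}.
\]
Let $G$ be the retarded inverse of the operator in \eqref{eqv}, so that $v_z=G(f(v_z)+g_z)$. There is $c\in(0,1)$, fixed from now on, such that
\begin{gather}
\|Gg\|_j\le C\sum_{i\le j}e^{-2c(j-i)}\|g\|'_i,\label{G}\\
\|g_z\|_j'\le Ce^{-2cj},\qquad \iint|g_z|\,(|v_z|+|\partial_\tau v_z|+|g_z|)\,dy\,d\tau\le C.\label{source}
\end{gather}
Indeed, with $r=\frac{2(N+1)}{N-1}\ge q$, Tataru \cite[Theorem 3]{Ta} proved that
\[
\|A^{-1/2}\sin(t\sqrt A)\|_{L^{r'}\to L^r}\le C(1+t)^{2/r}(\sinh t)^{-2/r}.
\]
With the Hardy--Littlewood--Sobolev inequality, this gives \eqref{G} for the exponent $r$. We then interpolate with the $L^2$ bound, which grows linearly. For \eqref{source}, use $dX=e^{-(N+1)\tau}d\tau\,dy$, and the fact that $S_j$ meets the support of $F$ in a set of Lebesgue measure $O(e^{-2j})$.

Let $\mathcal Y$ be a maximal $1$-separated subset of $\HH$.

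\begin{prop}[Uniform bounds at all blow-up points]\label{propbound}
There are exponents $2<q_1<q<q_2$ such that $v=v_z$ satisfies, for all $z\in\Gamma_0$ and all $j$,
\begin{equation}\label{bound}
\sum_{y\in\mathcal Y}\|v\|_{H^1(K(j,y))}^{q_1}+\sup_y\|v\|_{L^{q_2}(K(j,y))}\le C.
\end{equation}
Moreover, $\int_{j-1}^j(\|\partial_\tau v\|_2^2+\|\sqrt Av\|_2^2)\,d\tau+\alpha\int_0^\infty\|\partial_\tau v\|_2^2\,d\tau\le C$.
\end{prop}
{\bf Remark}: When $\alpha>0$, \eqref{eqv} is a damped Klein--Gordon equation, for which bounds of this kind are classical in flat space \cite{Fe,BRS}. Step 2 below is designed for $\alpha=0$, where the energy does not control the $L^2$ norm.

\medskip

{\it Proof}: Here $\|\cdot\|_2$ and $\|\cdot\|_q$ are norms on $\HH$. Set $\|v\|_*^2=((A+\alpha^2)v,v)$ and
\[
\mathcal E=\tfrac12\|v_\tau\|_2^2+\tfrac12\|v\|_*^2-\tfrac1q\|v\|_q^q,\qquad M=\|v_\tau\|_2^2+\|v\|_*^2+\|v\|_q^q.
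\]
By \eqref{source}, $\mathcal E(\tau)=-2\alpha\int_0^\tau\|v_\tau\|_2^2+O(1)$.

\medskip

{\bf Step 1: A bound on average}

We use the concavity method of Levine \cite{Le}. Let
\[
\Phi=1+\tfrac12\|v\|_2^2+\alpha\int_0^\tau\|v\|_2^2,\qquad J=\|v_\tau\|_2^2+2\alpha\int_0^\tau\|v_\tau\|_2^2,\qquad \Theta=\Phi'-\int_0^\tau(g_z,v).
\]
Then $\Phi'^2\le2\Phi J$, $|\Theta-\Phi'|\le C$ and
\begin{equation}\label{levine}
\Theta'\ge\frac{p+3}2J+\frac{p-1}2\|v\|_*^2-C\ge\frac{p+3}4\frac{\Phi'^2}\Phi-C.
\end{equation}
Fix $1<\gamma<\frac{p+3}4$. If $\Theta/\sqrt\Phi$ is large enough at some time, then \eqref{levine} shows that $\Theta\Phi^{-\gamma}$ increases from that time on, and $\Phi$ blows up in finite time. Hence $\Theta\le C\sqrt\Phi$, which gives $\Theta\le C(1+\tau)$. Integrating \eqref{levine}, we get $\int_0^\tau(J+\|v\|_*^2)\le C(1+\tau)$. It follows that
\[
\alpha\int_0^\infty\|v_\tau\|_2^2\le C,\qquad|\mathcal E|\le C,\qquad\int_0^\tau M\le C(1+\tau).
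\]

{\bf Step 2: Localization in time}

For $\eps\le1$, let $v^\flat=\one_{[0,\eps]}(\sqrt A)v$ and $v^\sharp=v-v^\flat$. For any $m>2$,
\begin{equation}\label{low}
\|v^\flat\|_{L^m}\le C_m\eps^{1/2}\|\sqrt Av^\flat\|_2.
\end{equation}
Indeed, the Plancherel density vanishes quadratically at $0$, so the kernel of $A^{-1}\one_{[0,\eps]}(\sqrt A)$ is bounded by $C\eps(1+d)e^{-\frac{N-1}2d}$. Convolution with this function maps $L^{m'}$ to $L^m$ by the Kunze--Stein phenomenon (see \cite{APV}).

The quantity $I=(v^\sharp,v_\tau)+\alpha\|v^\sharp\|_2^2$ satisfies $|I|\le CM/\eps$. Since $\mathcal E$ is bounded,
\[
I'=\|v^\sharp_\tau\|_2^2-\|v^\sharp\|_*^2+(f(v)+g_z,v^\sharp)\ge M/C-C-C\|v^\flat\|_q^q-h,\qquad\int h\le C.
\]
Fix $t\ge1$ and set $m(L)=1+\int_{t-L}^{t+L}M$ for $L\ge1$. Since $\|\sqrt Av^\flat_\tau\|_2\le\|v_\tau\|_2$, we have $\|\sqrt Av^\flat\|_2^2\le Cm(2L)$ on $[t-2L,t+2L]$. Thus $\|v^\flat\|_q^q\le C\eps^{q/2}m(2L)^{(q-2)/2}M$ there. This term is absorbed if $\eps$ is a small multiple of $m(2L)^{-\gamma}$, where now $\gamma=1-2/q<1$. Integrate between two times, one in $[t-2L,t-L]$ and one in $[t+L,t+2L]$, at which $M\le m(2L)/L$. We obtain
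\[
m(L)\le CL+C\,m(2L)^{1+\gamma}/L.
\]
By Step 1, $m(L)\le C'L$ for $L\ge t$, and we may take $C'\ge2C$. As $\gamma<1$, this bound passes from $2L$ to $L$ as long as $L$ exceeds a constant independent of $t$. Hence $\int_{t-1}^{t+1}M\le C$.

Now take $\eps=1$. Then $v^\sharp$ is bounded in $H^1(S_j)$ and $v^\flat_\tau$ in $L^2(S_j)$. By \eqref{low}, $v^\flat$ and $Av^\flat$ are bounded in $L^\infty_\tau L^{q_1}$. This gives the first bound in \eqref{bound}.

\medskip

{\bf Step 3: Higher integrability}

If $\alpha>0$, then $q<r$, and the Sobolev embedding allows $q_2=r$. Assume $\alpha=0$. After a dilation and a Lorentz transformation, a cell is a fixed compact subset of the open light cone. Near it, $u$ is bounded in $H^1\cap L^q$ of space-time and the source is bounded in $L^2$. On the sections of a small truncated backward cone, let $e(t)=1+\int(|\nabla_{t,x}u|^2+|u|^q)\,dx$, so that $\int e\,dt\le C$.

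Rescaling a length $\varrho$ to $1$ multiplies the integral in $e(t)$ by $\varrho$. Apply the small data theory on unit balls after this rescaling, with $\varrho=c'/e(t)$ and $c'$ small. We get $e(t')\le C'e(t)$ for $0\le t'-t\le c'/e(t)$. Therefore, each passage of $e$ from a value $E$ to $2C'E$ contributes at least $c'$ to $\int e\,dt$. There are boundedly many successive passages, so $e$ is bounded on the upper half of the cone. The Sobolev embedding in space concludes the proof.\fin

\bigskip

By H\"older's inequality, there is $\vartheta>0$ such that any $v$ satisfying \eqref{bound} and any measurable set $Z$ satisfy
\begin{equation}\label{interp}
\|v\one_Z\|_j\le C\sup_y\|v\one_Z\|_{L^1(K(j,y))}^\vartheta.
\end{equation}
Let $z_n\in\Gamma_0$, $s_n\to\infty$, and let $\Lambda_n$ be Lorentz transformations with $\Lambda_no=y_n$. A subsequence of $v_{z_n}(s_n+\cdot,\Lambda_n\cdot)$ converges in $L^q_{\rm loc}$. We call the limit $\bar v$ a {\it profile} at $(s_n,y_n)$. It satisfies \eqref{bound} on $\R\times\HH$. By \eqref{G} and the finite speed of propagation, $\bar v=Gf(\bar v)$.

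\section{A rigidity theorem and the self-similarity of profiles}\label{secrig}
Set $\omega_z(j)=\sup_{0\le t\le1}\|v_z(\cdot+t)-v_z\|_j$.

\begin{prop}[All profiles at a fixed point are stationary]\label{propquiet}
For every $z\in\Gamma_0$, $\omega_z(j)\to0$ as $j\to\infty$.
\end{prop}
When $\alpha=0$, equation \eqref{eqv} has no damping, and this is a consequence of the following result. We denote by $G^*$ the advanced inverse.

\begin{theor}[Rigidity in the conformal case]\label{thrig}
Assume $\alpha=0$. If $\bar v$ satisfies \eqref{bound} on $\R\times\HH$ and $\bar v=Gf(\bar v)=G^*f(\bar v)$, then $\bar v$ does not depend on $\tau$.
\end{theor}
{\bf Remark}: The use of both Duhamel formulas comes from Tao \cite{Tao}. The principle that solutions which do not radiate should be stationary is that of Duyckaerts, Kenig and Merle \cite{DKM}.

\medskip

{\it Proof of Proposition \ref{propquiet} assuming Theorem \ref{thrig}}: By \eqref{interp}, it suffices to show that every profile with $z_n=z$ is stationary. If $\alpha>0$, this follows from Proposition \ref{propbound}. If $\alpha=0$, let
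\[
v_L=v_z-G^*(f(v_z)+g_z)=\lim_{t\to\infty}(G-G^*)\big((f(v_z)+g_z)\one_{\tau<t}\big).
\]
The function under the limit is the free wave with the same data as $v_z$ at time $t$. Its energy is bounded along a sequence of times, so $v_L$ is a free wave of finite energy. The energy controls $\|\cdot\|_j$ by \eqref{low}, and waves with data in $C_c^\infty$ decay by \eqref{G}. By density, $\|v_L\|_j\to0$. Thus every profile satisfies $\bar v=G^*f(\bar v)$, and Theorem \ref{thrig} applies.\fin

\bigskip

{\it Proof of Theorem \ref{thrig}}: Note that $q=r$ here.

\medskip

{\bf Step 1: $\bar v\in L^q(\{|\tau|\le d(y)+R\})$ for every $R$}

First, let $v=Gf(v)$ satisfy \eqref{bound} and vanish on $\{\tau<b(y)\}$, where $b$ is $1$-Lipschitz. We claim that $v\equiv0$. Let $m=\sup_j\|v\one_{\tau<b+\delta}\|_j$. By \eqref{interp}, $m$ is small if $\delta$ is small, independently of $b$. By \eqref{G} and the finite speed of propagation, $m\le Cm^p$. So $m=0$, and we iterate.

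Now let $Z_R=\{0\le\tau\le d(y)+R\}$ and $b_j(R)=\|\bar v\one_{Z_R}\|_j$. With $v^0=G(f(\bar v)\one_{\tau<0})$, we have $\|v^0\|_j\le Ce^{-2cj}$ and
\[
b_j(R)\le\|v^0\one_{Z_R}\|_j+C\sum_{1\le i\le j}e^{-2c(j-i)}b_i(R)^p.
\]
Hence $b_j(R)$ decays exponentially as soon as it is eventually small. For $R$ very negative, the first term is uniformly small, and so is $b_j(R)$ by a continuity argument in time.

Let $R_*$ be the supremum of the $R$ such that $b_j(R)\to0$, and suppose that it is finite. By \eqref{interp}, there are cells $K(j_n,y_n)$ with $j_n\to\infty$ and $j_n-d(y_n)$ bounded, on which $\bar v$ does not tend to zero. The limit of $\bar v$ recentered on these cells is nonzero and satisfies $v=Gf(v)$. It vanishes on $\{\tau<b(y)\}$, where $b=\lim(d(\Lambda_n\cdot)+R_*-j_n)$. This contradicts the claim. Negative times are treated in the same way, using $G^*$.

\medskip

{\bf Step 2: Extension by zero}

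The map $(\tau,y)\mapsto(t,x)=\Omega\,(\sinh\tau,y')$, with $\Omega=(\cosh\tau+y_0)^{-1}$, is conformal from $\R\times\HH$ onto $\Diamond=\{|t|+|x|<1\}$. The function $\bar u=\Omega^{-\beta}\bar v$ solves $\Box\bar u=f(\bar u)$ in $\Diamond$. The $L^q$ norms are preserved, and $G$, $G^*$ become the retarded and advanced potentials of $\Box$, restricted to $\Diamond$. By Step 1, $\bar u\in L^q(\Diamond\cap\{|t|<1-\eps\})$ for every $\eps>0$.

We claim that
\begin{equation}\label{weak}
\int_\Diamond\big(\bar u\,\Box\varphi-f(\bar u)\varphi\big)\,dX=0
\end{equation}
for all $\varphi\in C_c^\infty(\{|t|<1\})$ vanishing on the equator $\{t=0,|x|=1\}$. The functions $\rho_\pm=(1\mp t)^2-|x|^2$ vanish together only on the equator, where their differentials are independent. So $\varphi=\rho_+\varphi_++\rho_-\varphi_-$ with $\varphi_\pm\in C_c^\infty(\{|t|<1\})$. By symmetry, we may assume that $\varphi=\rho_+\varphi_+$.

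Then $\varphi$ vanishes on the upper boundary of $\Diamond$, which is characteristic. Therefore $\varphi$ coincides in $\Diamond$ with the advanced potential of $\one_\Diamond\Box\varphi$. By duality, the retarded potential $\bar u_j$ of $f(\bar u)\one_{S_j}$ satisfies $\int_\Diamond\bar u_j\Box\varphi=\int_{S_j}f(\bar u)\varphi$. The image of $S_i$ has measure $O(e^{-2|i|})$, so \eqref{G} shows that $\sum_j\bar u_j$ converges to $\bar u$ in $L^1(\Diamond)$. This proves \eqref{weak}.

Translation in $\tau$ is the flow of the conformal Killing field $\frac12(1-t^2-|x|^2)\partial_t-t\,x\cdot\nabla$. For small times $\delta$, this flow is smooth near $\overline\Diamond$. It fixes the two tips, and it fixes the equator pointwise with conformal factor $1$. Denote by a subscript $\delta$ its conformal action on functions. For any $\varphi\in C_c^\infty(\{|t|<1\})$, the function $\varphi_{-\delta}-\varphi$ vanishes on the equator and near the tips. By \eqref{weak} and conformal invariance, $\psi=(\bar u_\delta-\bar u)\one_\Diamond$ satisfies
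\[
\Box\psi=V\psi\quad\mbox{in }\{|t|<1\},\qquad \psi\in L^q_{\rm loc},\qquad V\in L_{\rm loc}^{(N+1)/2}.
\]

{\bf Step 3: Unique continuation}

We first check that $(\psi,\partial_t\psi)$ is continuous in $H^{1/2}\times H^{-1/2}$. By the Strichartz estimate, $\psi$ is the sum of such a function and of a free wave. This free wave is $H^{1/2}_{\rm loc}$ outside $\overline\Diamond$. Every null line has points outside $\overline\Diamond$ with $|t|<1$, so the free wave is $H^{1/2}_{\rm loc}$ everywhere, by propagation of singularities.

For $k\ge1$, write $\Box_k=e^{kx_1}\Box e^{-kx_1}=\partial_t^2+m(D_x)^2$, where $m(\xi)^2=|\xi|^2-k^2+2ik\xi_1$ and ${\rm Im}\,m\ge0$. By Kenig, Ruiz and Sogge \cite[Theorem 2.1]{KRS}, the Fourier multiplier $\Box_k^{-1}$ maps $L^{q'}(\R^{1+N})$ to $L^q(\R^{1+N})$, uniformly in $k$. For $H$ supported in $\overline\Diamond$, we also have
\[
\|\Box_k^{-1}H\|_{L^q(|t|<1)}\le Ck^C\|H\|_{L^1H^{-1/2}}.
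\]
Indeed, $\Box_k^{-1}$ is the convolution in $t$ with $e^{i|t|m}/(2im)$. We have $|m|\simeq|\xi|$ for $|\xi|\ge2k$, and $\int_{|\xi|\le2k}|m|^{-2}=Ck^{N-2}$. This gives a polynomial bound in $L^\infty(H^{1/2}\times H^{-1/2})$, and we apply the Strichartz estimate for $\Box$.

Let $\chi(t)\in C_c^\infty(-1,1)$ be equal to $1$ for $|t|\le1-\eps$. Then $\Box(\chi\psi)=V\chi\psi+H$, where $H\in L^1H^{-1/2}$ is supported in $\{|x|\le\eps\}$. Thus
\[
\|e^{kx_1}\chi\psi\|_{L^q}\le C\|e^{kx_1}V\chi\psi\|_{L^{q'}}+C_\eps e^{2\eps k}.
\]
Suppose that the maximum $b$ of $x_1$ on the support of $\chi\psi$ exceeds $2\eps$. Choose $b'\in(2\eps,b)$ so close to $b$ that $V$ is small in $L^{(N+1)/2}$ on the part of this support where $x_1>b'$. After absorption, $\|e^{kx_1}\chi\psi\|_{L^q}\le Ce^{kb'}$. Letting $k\to\infty$ contradicts the definition of $b$. Since $\eps$ and the direction $x_1$ are arbitrary, $\psi=0$.\fin

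\section{Comparison of the behaviors at two nearby points}\label{seccomp}
Let $\Gamma(\eta,m)$ be the set of $z\in\Gamma_0$ such that $\omega_z(j)\le\eta$ for all $j\ge m$. By Proposition \ref{propquiet}, $\Gamma_0=\bigcup_m\Gamma(\eta,m)$ for every $\eta>0$. In this section and the next, $z\in\Gamma(\eta,m)$ and times are integers (we omit integer parts). A time is {\it large} if it exceeds a threshold which may depend on $m$ and on the small parameters, but not on $z$. In arguments by contradiction, we will thus have $\eta_n\to0$ and $s_n-m_n\to\infty$, so that all profiles are stationary.

A nonzero profile satisfies $\sup_j\|\bar v\|_j\ge1/C$, by \eqref{G}. Using \eqref{interp}, we fix $\eps_*>0$ such that its $L^q$ norm is at least $3\eps_*$ on some cell. The {\it active set} of $z$ at time $j$ is
\[
\A_j=\{y\in\HH:\|v_z\|_{L^q(K(j,y))}\ge\eps_*\}.
\]
It is covered by a bounded number of unit balls, and
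\begin{equation}\label{inactive}
\|v_z\one_{y\notin\A_j}\|_j\le C\eps_*^\vartheta.
\end{equation}
We take $\eps_*$ small enough for the absorption arguments based on \eqref{inactive}.

Let $[\phi]_j$ be the supremum of $|\iint\phi\chi|$ over all $\chi$ with $\|\chi\|_{C^2}\le1$ supported in a cell $K(j,y)$, $y\in\A_j$. For $\xi\in\R^{1+N}$, set $\dot v_\xi=e^{-\beta\tau}(\partial_\xi u)(z-e^{-\tau}y)$ and
\[
n_j(\xi)=e^j\sup_{y\in\A_j}|\xi|_y,\qquad \ell_j(\xi)=[\dot v_\xi]_j,\qquad\bar\ell_j=\max_{i\le j}\ell_i,
\]
with $\sup\emptyset=0$. Thus $n_j$ is the size of a translation as seen from the active cells, and the seminorm $\ell_j$ is its effect on the solution. Moving derivatives and translations to the test function, we get
\begin{equation}\label{taylor}
\ell_j\le Cn_j,\qquad [v_{z+h}-v_z-\dot v_h]_j\le Cn_j(h)^2\quad\mbox{if $n_j(h)$ is small}.
\end{equation}

\begin{lem}[Slow motion]\label{lemslow}
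There is $C_0$ such that for any $B\ge1$, if $\eta$ is small, $j$ is large and $|i-j|\le B$, then every point of $\A_j$ is within distance $C_0$ of a point of $\A_i$.
\end{lem}
{\it Proof}: Every point of $\A_j$ is within a bounded distance of some $y$ with $\|v_z\|_{L^q(K(j,y))}\ge2\eps_*$. Otherwise we would find a nonzero stationary profile with norm at most $2\eps_*$ on all cells. This $y$ belongs to $\A_i$ if $B\eta\le\eps_*$.\fin

\medskip

Consequently, for any $\lambda>0$, if $\eta$ is small and $i\le j$ are large,
\begin{equation}\label{growth}
C^{-1}e^{(1-\lambda)(j-i)}n_i\le n_j\le Ce^{(1+\lambda)(j-i)}n_i.
\end{equation}
To measure the difference $\phi$ of two solutions, we use
\[
\|\phi\|_{(j)}=e^{-cj}+\sup_{i\le j}e^{-c(j-i)}\|\phi\|_i.
\]

\begin{lem}[Estimates for differences]\label{lemdiff}
Let $v$ and $v+\phi$ be two solutions of \eqref{eqv} of the form considered in Section \ref{secbound}, with sources satisfying \eqref{source}. Assume that they are defined up to time $j$, with bounded slab norms.\\
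(i) {\bf (Stability)} If $v$ is global and satisfies \eqref{bound}, and if $\|\phi\|_{(j)}$ is small, then $v+\phi$ is defined up to time $j+1$ and $\|\phi\|_{(j+1)}\le C_1\|\phi\|_{(j)}$.\\
(ii) {\bf (Control by the active cells)} If $\|v-v_z\|_i\le\eps_*$ and $\|v+\phi-v_z\|_i\le\eps_*$ for $i_0<i\le j$, then
\[
\|\phi\|_{(j)}\le Ce^{-c(j-i_0)}\|\phi\|_{(i_0)}+C\max_{i_0<i\le j}e^{-c(j-i)}[\phi]_i.
\]
\end{lem}
{\it Proof}: We have $\phi=G(V\phi+g)$, with $V=\int_0^1f'(v+\sigma\phi)\,d\sigma$ and $\|g\|'_i\le Ce^{-2ci}$.

(i) By \eqref{interp}, we can cut $[j,j+1]$ into boundedly many intervals on which $v$ is small in $L^q$. On each of them, use \eqref{G}, a continuity argument and the continuation criterion.

(ii) By \eqref{inactive} and \eqref{bound}, $V$ is on $S_i$ the sum of a function which is small in $L^{q/(q-2)}$ and of a bounded function supported in $\{y\in\A_i\}$. Hence, with $\delta$ small,
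\[
\|V\phi\|_i'\le\delta\|\phi\|_i+C\sup_{y\in\A_i}\|\phi\|_{L^2(K(i,y))}.
\]
The operator $G$ gains half a derivative locally, by the Strichartz estimate. With \eqref{G}, it follows that $G$ is compact from the norm $\sup_{i'\le i}e^{-c(i-i')}\|\cdot\|'_{i'}$ to $L^2(K(i,y))$. Ehrling's lemma then gives $\|\phi\|_{L^2(K(i,y))}\le\delta'\|\phi\|_{(i)}+C_{\delta'}[\phi]_i$ for any $\delta'>0$. We insert these bounds in \eqref{G} and absorb the small terms.\fin

\begin{lem}[Nearby vertices]\label{lemnear}
There is $\eps_1>0$ such that, if $\eta$ is small, $j$ is large and $n_j(h)\le\eps_1$, then $v_{z+h}$ is defined up to time $j$ and
\begin{equation}\label{near}
\|v_{z+h}-v_z\|_{(j)}\le C\big(e^{-cj}+\bar\ell_j(h)+n_j(h)^2\big).
\end{equation}
Moreover, given $\lambda>0$, if $\eta$ is small and $j$ is large, then $\A_j\ne\emptyset$ and
\begin{equation}\label{euclid}
e^{(1-\lambda)j}|\xi|\le n_j(\xi)\le e^{(1+\lambda)j}|\xi|,\qquad\bar\ell_j\le Cn_j.
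\end{equation}
\end{lem}
{\it Proof}: Fix a large time $i_0$, and assume for the moment that $|h|$ is also small, depending on $i_0$. By continuity of translations, $\phi=v_{z+h}-v_z$ satisfies $\|\phi\|_{(i_0)}\le2e^{-ci_0}$. By \eqref{growth}, $n_i(h)\le C\eps_1$ for $i_0\le i\le j$. We argue by induction on $i$. Item (i) of Lemma \ref{lemdiff} makes $\phi$ small on the next slab, and item (ii) with \eqref{taylor} restores \eqref{near}.

If $\A_j$ were empty at one large time, it would be empty at all large times, by Lemma \ref{lemslow}. Then $v_{z+h}$ would be global for all small $h$, which is impossible since $z\in\Gamma$. As $\A_{i_0}\subset B(o,i_0+C)$, \eqref{euclid} follows from \eqref{growth} with $\lambda/2$. It also shows that the additional assumption on $|h|$ is automatic for $j$ large.\fin

\bigskip

We say that a time $j$ is {\it $\eps$-solitonic} if for every $y\in\A_j$, there are a sign and $b\in\HH$ such that $\|v_z\pm Q_b\|_{L^q(K(j,y))}\le\eps$. We fix $C_2$ larger than the diameter of the active set of $Q_o$. From now on, a plane is a linear subspace of $\R^{1+N}$.

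\begin{lem}[Almost invariant directions]\label{lemflat}$ $\\
(i) Given $\eps$ and $L$, there is $\theta>0$ such that the following holds for $\eta$ small and $s$ large. If $\ell_s\le\theta n_s$ on a plane $E$ with $\dim E\ge N-1$, then $E$ is spacelike and all times in $[s-L,s+L]$ are $\eps$-solitonic. If $\dim E=N$, then ${\rm diam}\,\A_s\le C_2$.\\
(ii) Given $\theta>0$, if $\eta$ is small, $s$ is large, $z+h\in\Gamma(\eta,m)$ and $n_s(h)\le3$, then $\ell_s(h)\le\theta$.
\end{lem}
{\it Proof}: A stationary profile $\bar v\not\equiv0$ is bounded, by elliptic regularity. It defines a solution $\bar u$ in the backward light cone of the origin, homogeneous of degree $-\beta$. The restriction of $\partial_\xi\bar u$ to the hyperboloid solves a linear elliptic equation with a bounded potential. Thus $\partial_\xi\bar u$ vanishes everywhere if it vanishes on a cell.

In that case, $\xi$ is spacelike or zero, since $\bar u$ tends to zero along past-directed causal rays. If this happens for $N-1$ independent vectors, then in some Lorentz frame $\bar u=(t^2-x_1^2)^{-\beta/2}\psi({\rm argth}(x_1/t))$, where $\psi''=\beta^2\psi-f(\psi)$ and $\psi\in L^q(\R)$. So $\psi$ is a translate of $\pm\kappa_0\cosh^{-\beta}$, and $\bar v=\pm Q_b$. The invariant directions of this solution are those orthogonal to $b$.

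(i) Take a sequence with $\theta_n\to0$ and planes $E_n$. We claim that $e^{2s}\langle\xi,\xi\rangle\ge n_s(\xi)^2/C$ on $E_n$ for $n$ large. Otherwise, the profile at an active point where $n_s(\xi)$ is attained would be invariant in a causal direction. Since $|\xi|_y^2\ge\langle\xi,\xi\rangle$, the norms $n_s$ and $e^s|\cdot|_y$ are equivalent on $E_n$ for {\it every} $y\in\A_s$. Thus every profile at active points has $N-1$ invariant directions, and is a soliton. With Lemma \ref{lemslow}, this gives the first assertion.

Suppose that $\dim E_n=N$ and ${\rm diam}\,\A_s>C_2$. Then we have two solitons with centers $b_n,b_n'$, and $d(b_n,b'_n)\to\infty$. The span of $b_n$ and $b_n'$ contains some $\xi\in E_n$ with $\langle\xi,\xi\rangle=1$. By the above, $\langle\xi,b_n\rangle\to0$ and $\langle\xi,b_n'\rangle\to0$. In this two-dimensional Minkowski space, this forces $d(b_n,b_n')\to0$, a contradiction.

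(ii) In the frame of an active point, the rescaled vectors $h$ converge to some $\bar h$. The limit $\bar u$ is homogeneous of degree $-\beta$ both about $0$ and about $\bar h$, on the intersection of the two cones. Subtracting the two Euler identities gives $\partial_{\bar h}\bar u=0$.\fin

\bigskip

Fix a nonnegative, nonzero, radial test function supported in $K(0,o)$, and let $\chi_{s,y}$ be its translate to $K(s,y)$.

\begin{lem}[Growth rates near decoupled solitons]\label{lemrate}
Given $\lambda\in(0,\frac14)$, there are $\eps$ and $C$ such that the following holds for $\eta$ small and $s_0$ large. Assume that the times in $(s_0,s_1]$ are $\eps$-solitonic. Let $\phi=v_{z+h}-v_z$ have bounded slab norms up to time $s_1$, with $\|\phi\|_j\le\eps$ on $(s_0,s_1]$. Let $Z\subset\A_{s_1}$ be such that $\A_{s_1}$ lies within distance $C_2$ of $Z$. Then, for $s_0\le j\le s_1$,
\begin{align}
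\|\phi\|_j&\le Ce^{(1+\lambda)(j-s_0)}\|\phi\|_{(s_0)},\label{fast}\\
\|\phi\|_j&\le Ce^{\lambda(j-s_0)}\|\phi\|_{(s_0)}+Ce^{-(1-\lambda)(s_1-j)}\sup_{y\in Z}\Big|\iint\phi\,\chi_{s_1,y}\Big|.\label{slow}
\end{align}
\end{lem}
{\it Proof}: {\bf Step 1: A linear Liouville property}

Let $Q=Q_o$ and $\mathcal L=A+\alpha^2-f'(Q)$. In the coordinates $Y=y'/y_0$,
\[
(\mathcal L(Q\varphi),Q\varphi)=\kappa_0^2\int_{|Y|<1}\big(|\nabla\varphi|^2-(Y\cdot\nabla\varphi)^2-(2\beta+2)\varphi^2\big)\rho\,dY.
\]
The form given by the first two terms is diagonalized in $L^2(\rho\,dY)$ by orthogonal polynomials, with eigenvalue $k(k+2\beta+1)$ in degree $k$. Hence $\mathcal L$ has exactly one negative direction. The corresponding eigenfunction is $\phi_0=y_0^{-\beta-1}>0$, with eigenvalue $-1-2\alpha$.

Suppose that $\bar\phi=G(f'(Q)\bar\phi)$ and $\|\bar\phi\|_j\le Ce^{\lambda j}$ for $j\le0$. Since $f'(Q)=Cy_0^{-2}$, the source obeys the same bound in $L^2(S_j)$. So $(\bar\phi,\bar\phi_\tau)$ is $O(e^{\lambda\tau})$ in $H^1\times L^2$ as $\tau\to-\infty$. On $\phi_0^\perp$, the flow of $\bar\phi_{\tau\tau}+2\alpha\bar\phi_\tau+\mathcal L\bar\phi=0$ grows at most linearly, so this component vanishes. On $\phi_0$, the rates are $1$ and $-1-2\alpha$. Therefore $\bar\phi$ is a multiple of $e^\tau\phi_0$.

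\medskip

{\bf Step 2: Compactness}

Let $m(j)$ be the right-hand side of \eqref{fast} or \eqref{slow}, with $C=1$. If the estimate fails, there is a sequence with $\eps_n\to0$ along which $\max_j\|\phi\|_j/m(j)\to\infty$. Let $j_n$ achieve the maximum, and let $\tilde\phi=\phi/\|\phi\|_{j_n}$. Then $\|\phi\|_{(s_0)}/\|\phi\|_{j_n}\to0$, so $j_n-s_0\to\infty$ by Lemma \ref{lemdiff}(i). By Lemma \ref{lemdiff}(ii), $[\tilde\phi]_i\ge1/C$ for some $i\le j_n$ at bounded distance from $j_n$.

Recenter at the corresponding active cell. The profile of $v_z$ there is stationary and equals a soliton on a cell, hence everywhere. We may assume that it is $\pm Q$. The weak limit $\bar\phi$ of $\tilde\phi$ is nonzero and satisfies the hypotheses of Step 1. Thus it is a nonzero multiple of $e^\tau\phi_0$.

In the case of \eqref{fast}, this contradicts the bound $\|\bar\phi\|_j\le Ce^{(1+\lambda)j}$ for $j\le0$. In the case of \eqref{slow}, if $s_1-j_n\to\infty$, it contradicts the bound $\|\bar\phi\|_j\le Ce^{(1-\lambda)j}$ for $j\ge0$. If $s_1-j_n$ stays bounded, then a point of $Z$ stays at bounded distance, by Lemma \ref{lemslow}. So $\bar\phi$ is orthogonal to some $\chi_{s,y}$, which is impossible since $\phi_0>0$.\fin

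\begin{prop}[Propagation and improvement of invariance]\label{propkey}
Let $0<\lambda\le c/100$. There are $\eps$, $C$ and $L_0$ such that, for $\eta$ small and $s$ large:\\
(i) {\bf (Propagation)} If the times in $(s,t]$ are $\eps$-solitonic, then
\[
\bar\ell_t\le Ce^{(1+2\lambda)(t-s)}\big(\bar\ell_s+e^{-cs/2}n_s\big).
\]
(ii) {\bf (Improvement due to a second point)} Let $z+h\in\Gamma(\eta,m)$, $n_s(h)\le3$, $L_0\le L\le cs/2$ and $t\ge s+L$. If the times in $(s-L,t]$ are $\eps$-solitonic, then
\[
\bar\ell_t(h)\le Ce^{-L/3}e^{(1+2\lambda)(t-s)}.
\]
(iii) {\bf (A single soliton)} If the times in $(s/2,s]$ are $\eps$-solitonic and ${\rm diam}\,\A_s\le C_2$, then $\bar\ell_s(\xi)\le e^{(1-c/5)s}|\xi|$ on some $N$-plane.
\end{prop}
{\it Proof}: (i) Assume first that $t-s\le B$, with $B$ fixed. By homogeneity, we may consider $h$ with $n_s(h)=e^{-cs/2}$. From \eqref{near}, \eqref{fast} and \eqref{taylor},
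\[
\bar\ell_t(h)\le Ce^{(1+\lambda)(t-s)}\bar\ell_s(h)+C_Be^{-cs/2}n_s(h),
\]
where $C$ does not depend on $B$. Choose $B$ such that $C\le e^{\lambda B}$ and iterate. The errors are summable by \eqref{growth}.

(ii) Let $\phi=v_{z+h}-v_z$. By \eqref{growth} and \eqref{near}, $\|\phi\|_{(s-L)}\le Ce^{-(1-\lambda)L}$. Let $s_1\le s+L$ be maximal such that $\|\phi\|_j\le\eps$ on $[s-L,s_1]$. On this interval, \eqref{slow} gives
\[
\|\phi\|_j\le Ce^{-(1-3\lambda)L}+Ce^{-(s_1-j)/2}.
\]
Thus, for $L_0$ large and some constant $B$, we have $\|\phi\|_j\le\eps/2$ at $j=\max(s_1-B,s-L)$. Both vertices are in $\Gamma(\eta,m)$, so $\|\phi\|_{s_1+1}\le\eps/2+2\eta(B+1)\le\eps$. Hence $s_1=s+L$.

Now \eqref{slow} gives $\|\phi\|_j\le Ce^{-(1-2\lambda)L}$ for $s-L\le j\le s-L/2$. By \eqref{taylor} and \eqref{growth}, $\bar\ell_{s-L/2}(h)\le Ce^{-(1-2\lambda)L}$. We conclude by applying (i) from the time $s-L/2$.

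(iii) Take $y\in\A_s$, and an $N$-plane in the kernel of the linear form $\xi\mapsto\iint\dot v_\xi\,\chi_{s,y}$. Let $L=cs/4$, and let $h$ be in this plane, with $n_s(h)=e^{-L}$. By \eqref{near} and \eqref{taylor}, $\|\phi\|_{(s-L)}\le Ce^{-(2-\lambda)L}$ and $|\iint\phi\,\chi_{s,y}|\le Ce^{-2L}$. Applying \eqref{slow} with $Z=\{y\}$, then \eqref{taylor}, we get $\bar\ell_s(h)\le Ce^{-(1-2\lambda)L}n_s(h)$. It remains to use \eqref{euclid}.\fin

\section{Size of the exceptional set}\label{secdim}
We say that $z\in\Gamma_0$ is {\it cylindrical} if there is $\mu>0$ such that, for all sufficiently large $s$,
\begin{equation}\label{cyl}
\bar\ell_s(\xi)\le e^{(1-\mu)s}|\xi|\quad\mbox{on some $(N-1)$-plane }E_s.
\end{equation}

\begin{prop}[Dimension of the exceptional set]\label{propdim}
The non-cylindrical points of $\Gamma_0$ form a set of Hausdorff dimension at most $N-2$.
\end{prop}
{\bf Remark}: The alternative used below, between sets which span a plane and sets which are easy to cover, comes from quantitative stratification (Cheeger and Naber \cite{CN}, Naber and Valtorta \cite{NV}). Simon \cite{Si} used the presence of many singular points to obtain decay towards a cylinder. Here the solitons drift apart, and the covering has to follow their Lorentz frames.

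\medskip

{\it Proof}: Fix $\delta>0$ small and set $\lambda=c\delta^2/200$. Let $\eps$ be given by Proposition \ref{propkey}. We will choose a large integer $B$, then $L_0\ge B$ large, then $\eta$ small, independently of $m$. Let $\mathcal B_t$ be the set of $z\in\Gamma(\eta,m)$ for which \eqref{cyl} fails at the time $t$ with $\mu=\lambda$. A non-cylindrical point of $\Gamma(\eta,m)$ belongs to $\mathcal B_t$ for infinitely many $t$.

\medskip

{\bf Step 1: A tree of partitions}

At each large time $s$ which is a multiple of $B$, give to $z$ the label $\mathcal Y_s(z)$, defined as the set of points of $\mathcal Y$ within distance $1$ of $\A_s$. This set has bounded cardinality. By Lemma \ref{lemslow}, it leaves at most $C$ choices for $\mathcal Y_{s+B}(z)$. The norm $\nu_s=e^s\max_{y\in\mathcal Y_s(z)}|\cdot|_y$ is within a factor $3$ of $n_s$, and $\nu_{s+B}\le Ce^B\nu_s$. In this step, $C$ does not depend on $B$.

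We build nested partitions of $\Gamma(\eta,m)$, starting from a finite one. A piece at time $s$ consists of points with the same label, and has $\nu_s$-diameter at most $1$. We call it {\it spread} if it contains points $z_0,\dots,z_{N-1}$, each at $\nu_s$-distance at least $e^{-B}$ from the affine span of the preceding ones. Any piece can be divided into $Ce^{(N+1)B}$ pieces at time $s+B$. A piece which is not spread lies within $e^{-B}$ of an affine space of dimension $N-2$, and we divide it into at most $Ce^{(N-2)B}$ pieces. We fix $B$ such that $2C\le e^{\delta B}$.

\medskip

{\bf Step 2: A point of $\mathcal B_t$ lies in few spread pieces}

Let $t$ be large and $z\in\mathcal B_t$. Suppose that $z$ lies in a spread piece at a time $s\in[\delta t,(1-\delta)t]$, and let $E$ be spanned by the $z_i-z_0$. Every $\xi\in E$ is a combination of the vectors $z_i-z$, with coefficients at most $C_Bn_s(\xi)$. By both items of Lemma \ref{lemflat}, all times in $[s-L_0,s+L_0]$ are $\eps$-solitonic. Let $(s_0,s_1]$ be the maximal interval of $\eps$-solitonic times in $(0,t]$ which contains $s$. We claim that
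\begin{equation}\label{early}
s_0+L_0\le s\le s_0+\delta(s_1-s_0).
\end{equation}
If the second inequality fails, then $L=\min(s-s_0,s_1-s,cs/2)$ satisfies $L\ge L_0$ and $L\ge c\delta(s_1-s)/2$. By Proposition \ref{propkey}(ii) and \eqref{growth}, we have on $E$, for $L_0$ large,
\[
\bar\ell_{s_1}\le C_Be^{3\lambda(s_1-s)-L/3}n_{s_1}\le e^{-L/4}n_{s_1}.
\]
- If $s_1<t$, then $s_1+1$ is $\eps$-solitonic by Lemma \ref{lemflat}(i), provided that $L_0$ is large. This contradicts maximality.\\
- If $s_1=t$, then $L\ge c\delta^2t/2$. By \eqref{euclid}, \eqref{cyl} holds at time $t$ with $\mu=\lambda$, and this contradicts $z\in\mathcal B_t$.

Thus \eqref{early} holds. Since $L_0\ge B$, at most $\delta(s_1-s_0)/B$ multiples of $B$ satisfy it. Summing over the maximal intervals, and adding the times outside $[\delta t,(1-\delta)t]$, we see that $z$ lies in at most $4\delta t/B$ spread pieces before time $t$.

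\medskip

{\bf Step 3: Conclusion}

There are at most $2^{t/B}$ choices for the set of times at which the pieces are spread. Hence $\mathcal B_t$ is covered by $C(m,\delta)\,e^{(N-2+13\delta)t}$ pieces of the last generation before $t$. By \eqref{euclid}, their Euclidean diameter is at most $C_Be^{-(1-\lambda)t}$. So $\limsup_t\mathcal B_t$ has dimension at most $(N-2+13\delta)/(1-\lambda)$. We take the union over $m$, and let $\delta\to0$.\fin

\section{Construction of the one-dimensional solution}\label{sec1d}
{\it Proof of Theorem \ref{thmain}}: Cover $\Gamma$ by countably many compact sets $\Gamma_0$, and let $\Sigma$ be the projection to $\R^N$ of their non-cylindrical points. By Proposition \ref{propdim}, it remains to prove (i) and (ii) at a fixed cylindrical point $z$. Since $z$ belongs to some $\Gamma(\eta,m)$ for every $\eta$, we have
\[
\sup_{y\in\A_j}d(y)=o(j),\qquad n_j(\xi)=e^{j+o(j)}|\xi|.
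\]
Below, $\mu>0$ may decrease from line to line.

\bigskip

{\bf Part 1: The plane in \eqref{cyl} can be taken independent of $s$}

By Lemma \ref{lemflat}(i), all nonzero profiles at $z$ are solitons. Thus, for any $M$ and for $s$ large, no two points of $\A_s$ are at a distance in $(C_2,M]$. By Lemma \ref{lemslow}, only two cases may occur.

- {\it For all large $s$, ${\rm diam}\,\A_s>C_2$.} Since $\bar\ell_s\le\bar\ell_{s+1}$, we have $\ell_s(\xi)\le Ce^{(1-\mu)s}|\xi|$ on both $E_s$ and $E_{s+1}$. If the angle between these planes exceeded $e^{-\mu s/2}$, we would have $\ell_s=o(n_s)$ on an $N$-plane, against Lemma \ref{lemflat}(i). So $E_s$ converges exponentially fast to a plane $E$.

- {\it For all large $s$, ${\rm diam}\,\A_s\le C_2$.} We use instead the $N$-planes of Proposition \ref{propkey}(iii). They converge exponentially fast by the same argument, because $\R^{1+N}$ is not spacelike. Let $E$ be any $(N-1)$-plane in their limit.

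In both cases, \eqref{cyl} holds on $E$ with some exponent $\mu_0\le c/4$, and $E$ is spacelike. After a translation and a Lorentz transformation, which acts on $\HH$ as an isometry, we have $z=0$ and $E=\{t=x_1=0\}$. We write $u$, $T$ for $\tilde u$, $\tilde T$, and set $v=v_0$ and $x=(x_1,x')$.

\bigskip

{\bf Part 2: An approximate one-dimensional solution}

For $|x_1|<-t$, let $\bar u(t,x_1)$ be the average of $u(t,x_1,\cdot)$ on $\{|x'|\le\frac12\sqrt{t^2-x_1^2}\}$, and let
\[
\psi(\tau,\zeta)=e^{-\beta\tau}\bar u(-e^{-\tau}\cosh\zeta,-e^{-\tau}\sinh\zeta).
\]
This function is supported in $\{|\zeta|\le\tau+C\}$. Write
\[
y=(\cosh\varrho\cosh\zeta,\ \cosh\varrho\sinh\zeta,\ \omega\sinh\varrho),\qquad |\omega|=1,
\]
so that $dy=\cosh\varrho\,\sinh^{N-2}\varrho\,d\varrho\,d\zeta\,d\omega$. Seen as a function of $N+1$ variables, $\bar u$ becomes in hyperbolic variables
\[
\Pi\psi(\tau,y)=(\cosh\varrho)^{-\beta}\psi(\tau-\log\cosh\varrho,\zeta).
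\]
We use the same notation for slab norms on $\R\times\R$. By Jensen's inequality, $\|\psi\|_j\le C$. Since $\beta q-(N-1)\ge2$, any function $\varphi(\tau,\zeta)$ satisfies
\begin{equation}\label{Pi}
\|\varphi\|_j\le C(\|\Pi\varphi\|_j+\|\Pi\varphi\|_{j+1}),\qquad\|\Pi\varphi\|_j^q\le C\sum_{i\le j}e^{-2(j-i)}\|\varphi\|_i^q.
\end{equation}
We claim that
\begin{equation}\label{planar}
\|v-\Pi\psi\|_j\le Ce^{-\mu j}.
\end{equation}
Let $\nu>0$ be small.

- {\it The region $d(y)\ge\nu j$.} The backward light cones of its points in $S_j$ avoid the active sets for $\tau\ge(1-\nu/2)j$. By \eqref{inactive} and \eqref{G}, the slab norms of $v$ on the union of these cones decay exponentially from that time on. So $v$ is $O(e^{-\mu j})$ in $L^q$ in this region. The same then holds for $\psi$ on $\{|\zeta|\ge\nu j\}$, for any $\nu>0$. It holds for $\Pi\psi$ as well, because $d(y)\le\varrho+|\zeta|$.

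- {\it The region $d(y)\le\nu j$.} Let $X$ be the point of $\R^{1+N}$ corresponding to such a point of $S_j$. The segments joining $X$ to the points used in the average are parallel to $E$. They have length at most $Ce^{-(1-\nu)j}$, and they stay in the slabs $S_i$ with $(1-2\nu)j\le i\le j+1$. On these slabs, \eqref{near} and \eqref{cyl} give
\[
\|v_h-v\|_i\le e^{-2\mu_0j+o(j)}\qquad\mbox{for }h\in E,\ |h|\le e^{-(1+\mu_0)j}.
\]
Each segment is covered in $Ce^{(\mu_0+\nu)j}$ such steps, and the weights $e^{-\tau}$ vary by a factor at most $e^{C\nu j}$. So $v-\Pi\psi$ is $O(e^{-\mu_0j+C\nu j})$ in $L^q$ in this region. This proves \eqref{planar}.

\medskip

Let $P_1=(\partial_\tau+\beta)^2-\partial_\zeta^2$. Its retarded inverse $G_1$ has the kernel $\frac12e^{-\beta\tau}\one_{|\zeta|\le\tau}$. By the method of descent, $Gf(\Pi\psi)=\Pi G_1f(\psi)$. Set $\psi_1=G_1f(\psi)$ and $\psi_2=G_1f(\psi_1)$. From $v=G(f(v)+g_z)$, \eqref{planar} and \eqref{Pi}, we get $\|\psi_1-\psi\|_j\le Ce^{-\mu j}$.

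The form of the kernel shows that $\psi_1$ and $\psi_2$ are bounded and supported in $\{|\zeta|\le\tau+C\}$. It also shows that $\psi_2$ is Lipschitz, that $(\psi_2,\partial_\tau\psi_2)\in C(H^1\times L^2)$, and that $\|\psi_2(\tau)-\psi_1(\tau)\|_\infty\le Ce^{-\mu\tau}$. Consequently,
\begin{equation}\label{approx}
\|P_1\psi_2-f(\psi_2)\|_{L^2(\R)}+\sup_{|\zeta|\ge\tau/4}|\psi_2|\le Ce^{-\mu\tau}.
\end{equation}
By \eqref{planar}, all limits of translates of $\psi_2$ as $\tau\to\infty$ are $0$ or translates of $\pm\kappa_0\cosh^{-\beta}\zeta$. In particular, $\|\psi_2(\tau+t)-\psi_2(\tau)\|_\infty\to0$ as $\tau\to\infty$, locally uniformly in $t$.

\bigskip

{\bf Part 3: An exact solution, and proof of (i)}

Let $\mathcal L(\tau)=-\partial_\zeta^2+\beta^2-f'(\psi_2(\tau))$. The same operator with $\psi_2$ replaced by $0$ or $\kappa_0\cosh^{-\beta}$ has discrete spectrum below $\beta^2$. We can therefore choose $0<\gamma<\min(\mu,\beta)$ such that $2\beta\gamma-\gamma^2$ is in neither of these two spectra. Localizing approximate eigenfunctions by a partition of unity, we see that this number stays at a fixed distance from the spectrum of $\mathcal L(\tau)$ for $\tau$ large.

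By the spectral theorem, the frozen operator $\partial_\tau^2+2\beta\partial_\tau+\mathcal L(t)$ then has no growth rate near $-\gamma$. So it has a two-sided Green function $K_t$ such that $e^{\gamma\sigma}(K_t,K_t')(\sigma)$ is $O(e^{-\gamma'|\sigma|})$ from $L^2$ to $H^1\times L^2$, with $\gamma'>0$, uniformly for $t$ large.

Let $\mathcal F$ be the space of functions $F$ on $\{\tau\ge\tau_0\}$ supported in $\{|\zeta|\le\tau+C\}$, with the norm $\sup e^{\gamma\tau}\|F(\tau)\|_{L^2}$. Let $\chi$ be a smooth function of $\zeta/\tau$, equal to $1$ for $|\zeta|\le\tau/2$ and to $0$ for $|\zeta|\ge\tau$. Set
\[
RF=\chi\int_{\tau_0}^\infty K_t(\tau-t)F(t)\,dt+G_1((1-\chi)F).
\]
Then $RF$ has the same support property, and $e^{\gamma\tau}(RF,\partial_\tau RF)$ is bounded in $H^1\times L^2$ by $C\|F\|_{\mathcal F}$. The difference $(P_1-f'(\psi_2))RF-F$ consists of three terms:\\
- the term containing $\mathcal L(\tau)-\mathcal L(t)$, which is small because $\psi_2$ varies slowly;\\
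- the commutator with $\chi$, whose coefficients are $O(1/\tau)$;\\
- the term $f'(\psi_2)G_1((1-\chi)F)$. For $|\zeta|\ge\tau/4$, it is small by \eqref{approx}. For $|\zeta|\le\tau/4$, it only involves $F$ before the time $5\tau/6$, and it is small because $\beta>\gamma$.

Thus $(P_1-f'(\psi_2))R$ is invertible on $\mathcal F$ for $\tau_0$ large. Since $H^1(\R)\subset L^\infty$, the contraction principle and \eqref{approx} give a solution $\Psi$ of $P_1\Psi=f(\Psi)$ for $\tau\ge\tau_0$. It is supported in $\{|\zeta|\le\tau+C\}$, and $\Psi-\psi_2$ is $O(e^{-\gamma\tau})$ in $H^1\times L^2$.

Let $U(t,x_1)=e^{\beta\tau}\Psi(\tau,\zeta)$ be the corresponding solution of the one-dimensional wave equation, and let $t_*=-e^{-\tau_0}/2$. On $\{t\le t_*\}$, its support is bounded, and \eqref{approx} gives $|U|^{p-1}\le C(t^2-x_1^2)^{-1+\mu}$, which is integrable. By d'Alembert's formula and Gronwall's lemma, $U$ is bounded there. Hence $(U,\partial_tU)(t_*)$ belongs to $H^1\times L^2(|x_1|<|t_*|)$. We extend these data to $\R$, and still call $U$ the resulting solution. It is unchanged in the backward cone of the origin. Since $\Psi$ does not tend to zero, $T_U(0)=0$.

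Now view $U$ as a solution in $N$ dimensions, and let $v^U_h$ be the functions attached to it in Section \ref{secbound}. The functions $v^U_0$ and $\Pi\Psi$ differ only because of the modification in the past, which contributes $O(e^{-\mu j})$ to the slab norms. By \eqref{planar} and \eqref{Pi},
\begin{equation}\label{final}
\|v_0-v_0^U\|_j\le Ce^{-\mu j}.
\end{equation}
Finally, $|\tilde w|^q\rho\,dY\,ds=|v_0|^q\,dy\,d\tau$, the same identity holds for the difference, and $\tau\ge s$. So \eqref{final} gives (i).

\bigskip

{\bf Part 4: Proof of (ii)}

We may assume $\mu\le c$ in \eqref{final}. Let $\nu>0$ be small, $j$ large, $|h|\le e^{-j}$ and $s=(1-\nu)j$. By Lemma \ref{lemnear}, applied to $u$ and to $U$, both $v_h$ and $v_h^U$ are defined up to time $s$. By \eqref{near} and \eqref{final}, they are within $\eps_*$ of $v_0$ on the slabs $S_i$ with $s/2\le i\le s$. For these $i$, the translation by $h$ moves the active cells very little, so $[v_h-v_h^U]_i\le Ce^{-\mu i}$ by \eqref{final}. Lemma \ref{lemdiff}(ii) gives
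\[
\|v_h-v_h^U\|_{(s)}\le Ce^{-\mu s/2}.
\]
Suppose that $h$ lies on the blow-up graph of one of the two solutions. The corresponding function is global and satisfies \eqref{bound}. If $2\nu\log C_1<\mu/4$, we can apply Lemma \ref{lemdiff}(i) $2\nu j$ times, and the other function is defined up to time $(1+\nu)j$. In particular, the point $h-e^{-(1+\nu)j}o$ lies below the other graph.

We use this for $h=(T(x),x)$ and for $h=(T_U(x_1),x)$, with $e^{-j}\simeq|x|$. It follows that $|T(x)-T_U(x_1)|\le C|x|^{1+\nu}$, and Theorem \ref{thmain} is proved.\fin

\end{document}
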